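\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\T{\mathbb T}\def\U{\mathsf U}\def\TT{\mathcal T}\def\VV{\mathcal V}\def\CC{\mathcal C}
\def\B{\widetilde B}\def\ep{\varepsilon}\def\vt{\vartheta}\def\La{\Lambda}\def\ga{\gamma}
\def\ex{\mathbf{ex}}\def\inv{\mathbf{inv}}\def\ninv{\mathbf{ninv}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Oz}{Oz}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Newt}{Newt}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fract}{Fract}\DeclareMathOperator{\dlog}{dlog}

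\begin{document}
\title[Automorphisms and theta bases]{Automorphism groups of root of unity quantum cluster algebras and the invariance of theta bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wu and Yakimov classified the automorphisms of a root of unity quantum cluster algebra that fix its Frobenius center. We study the full automorphism group and prove three main theorems. The first decides exactly when all automorphisms preserve the Frobenius center. The second concerns classical upper cluster algebras of full rank with green-to-red sequences: up to a torus rescaling, every algebra isomorphism between them maps the Gross--Hacking--Keel--Kontsevich theta basis onto the theta basis. The third shows that, in the skew-symmetric case, the automorphisms at a root of unity, the automorphisms for generic $q$ and the Poisson automorphisms all come from one group of permutations of the theta basis. This includes a cluster analog of the Belov-Kanel--Kontsevich conjecture. As an application we obtain a root of unity form of the Andruskiewitsch--Dumas conjecture.
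\end{abstract}
\maketitle

\section{Introduction}
\subsection{Automorphism groups of quantum algebras at roots of unity}
We work over $\C$. A quantum algebra $R$ at a root of unity typically contains a central copy $Z_{\Fr}(R)$ of the commutative algebra $R_{\mathrm{class}}$ that it quantizes, called its Frobenius center. This gives a chain of groups
\[
\Oz(R)\subseteq\Aut(R/Z_{\Fr}(R))\subseteq\Aut(R,Z_{\Fr}(R))\subseteq\Aut(R).
\]The first three consist of the automorphisms that fix the center, fix the Frobenius center, and preserve the Frobenius center, respectively. Wu and Yakimov \cite{WY} computed the first two for root of unity quantum cluster algebras. Both are finite and abelian.

Much less is known about the other two. Yakimov's rigidity theorem for quantum tori \cite{Y} excludes roots of unity. The discriminant method \cite{CPWZ} handles special families of PI algebras, but nongraded automorphisms already occur for quantum matrices \cite{GL}.

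The group computed in \cite{WY} is the kernel of the restriction map
\[
\Aut(R,Z_{\Fr}(R))\longrightarrow\Aut(R_{\mathrm{class}}).
\]
The analogous map for Weyl algebras in positive characteristic underlies the conjecture of Belov-Kanel and Kontsevich \cite{BK} that a Weyl algebra and its Poisson limit have the same automorphism group. To find the image, one must first understand the automorphisms of a classical cluster algebra as an abstract algebra. These are known in rank two \cite{BD}, and there is a related result for character varieties of surfaces \cite{MS}.

Gross, Hacking, Keel and Kontsevich \cite{GHKK} constructed the theta basis of a cluster algebra from a seed. It is invariant under mutation, but there is no a priori reason for an algebra automorphism to respect it. Keel and Yu \cite{KY} proved that the theta basis of the \emph{mirror} of a smooth affine log Calabi--Yau variety containing a torus depends only on the variety. Here the question is whether an algebra determines its \emph{own} theta basis.

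We address the following three problems:
\begin{enumerate}
\item deciding when every automorphism preserves the Frobenius center,
\item proving that the theta basis is an invariant of the underlying algebra, and
\item determining which classical automorphisms can be quantized.
\end{enumerate}

\subsection{Quantum cluster algebras}
Let $\B$ be an $N\times\ex$ exchange matrix of full rank with columns $b^k$. Split the frozen indices as $\inv\sqcup\ninv$, according to whether the variable is inverted. Let $\ep^{1/2}$ be a primitive $\ell$-th root of unity, and let $\Omega$ be a skew-symmetric matrix over $\Z/\ell$ with $\B^\top\Omega\equiv[D\;0]$, where $D$ is a positive diagonal skew-symmetrizer of the principal part of $\B$. We always impose the condition

\medskip\noindent
{\bf(Coprime)} \emph{$\ell$ is odd and coprime to the diagonal entries of $D$.}
\medskip

Denote by $\U(\inv)$ and $\U_\ep(\inv)$ the upper cluster algebra and the root of unity upper quantum cluster algebra. We write $\U$ and $\U_\ep$ when all frozen variables are inverted. The diagonalizable group
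\[
\T:=\{\tau\in(\C^\times)^N\mid\tau^{b^k}=1,\ \forall k\in\ex\}
\]
acts on these algebras by rescaling the cluster variables. Its $\ell$-torsion subgroup $\T[\ell]$ is the Frobenius automorphism group \cite[Theorem A]{WY}.

\begin{thmintro}\label{A}
Let $\ell>1$ and $R=\U_\ep(\inv)$.
\begin{enumerate}
\item[(i)] The group $\T$ is normal in $\Aut(R,Z_{\Fr}(R))$ and has countable index.
\item[(ii)] The following are equivalent:
\begin{enumerate}
\item[(a)] no central Laurent monomial in the initial cluster has exponent $1$ at an index $j\in\ninv$;
\item[(b)] every automorphism of $R$ preserves $Z_{\Fr}(R)$;
\item[(c)] $\T$ has countable index in $\Aut(R)$;
\item[(d)] $R$ has no nonzero locally nilpotent derivation.
\end{enumerate}
In particular, they hold for $R=\U_\ep$.
\end{enumerate}
\end{thmintro}

If $\B$ has a green-to-red sequence, then $\U$ has the theta basis $\{\vt_g\mid g\in\Z^N\}$. This hypothesis holds for double Bruhat cells and braid varieties of all types, including open Richardson and positroid varieties \cite{CG,SW}.

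\begin{thmintro}\label{B}
Let $\B$ and $\B'$ be exchange matrices of full rank that have green-to-red sequences. Every $\C$-algebra isomorphism $\U'\to\U$ between their upper cluster algebras is uniquely of the form $\ga\circ\tau$, where $\tau\in\T'$ and $\ga$ maps the theta basis of $\U'$ onto that of $\U$. The induced bijection of $\Z^N$ is piecewise linear. In particular,
\[
\Aut(\U)=\T\rtimes\Gamma,
\]
where $\Gamma$ is the group of automorphisms that permute the theta basis.
\end{thmintro}

Now let $\La$ be an integral skew-symmetric matrix with $\B^\top\La=[D\;0]$, and take $\Omega=\La\bmod\ell$. It defines the Poisson bracket $\{x_i,x_j\}=\La_{ij}x_ix_j$ on $\U$ and the upper quantum cluster algebra $\U_t$ over $\C(t)$, where $t=q^{1/2}$. We will see that every $\phi\in\Aut(\U)$ satisfies
\[
\{\phi x_i,\phi x_j\}=\La^\phi_{ij}\,\phi x_i\,\phi x_j
\]
for an integer matrix $\La^\phi$. Set
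\[
\Gamma_0:=\{\ga\in\Gamma\mid\La^\ga=\La\},\qquad
\Gamma_\ell:=\{\ga\in\Gamma\mid\La^\ga\equiv\La\bmod\ell\}.
\]

\begin{thmintro}\label{C}
Assume that $\B$ has a green-to-red sequence, $D$ is a scalar matrix, and $\ell>1$.
\begin{enumerate}
\item[(i)] The specialized quantum theta functions form a basis of $\U_\ep$, and
\[
\Aut(\U_\ep)=\T\rtimes\Gamma_\ell,
\]
where $\Gamma_\ell$ permutes this basis in the same way as the classical one. Restriction to the Frobenius center gives an exact sequence
\[
1\to\T[\ell]\to\Aut(\U_\ep)\to\{\phi\in\Aut(\U)\mid\La^\phi\equiv\La\bmod\ell\}\to1.
\]
\item[(ii)] For $R=\U_\ep(\inv)$, the group $\Aut(R,Z_{\Fr}(R))$ is the semidirect product of $\T$ and the stabilizer of $\U(\inv)$ in $\Gamma_\ell$.
\item[(iii)] The group of Poisson automorphisms of $\U$ is $\T\rtimes\Gamma_0$, and
\[
\Aut_{\C(t)}(\U_t)=\T(\C(t))\rtimes\Gamma_0 .
\]
\end{enumerate}
\end{thmintro}

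Part (iii) is the cluster analog of the Belov-Kanel--Kontsevich conjecture. Theorems \ref{A} and \ref{B} hold in all skew-symmetrizable types. Theorem \ref{C} is limited to the skew-symmetric case because it uses the positivity theorem of Davison and Mandel \cite{DM}. We do not prove that the elements of $\Gamma$ are given by sequences of mutations, and the proofs do not need this.

The proofs start from the fact that tropical points are detected by a volume form \cite{GHK}. Together with the valuative independence theorem of Cheung, Magee, Mandel and Muller \cite{CMMM}, this matches two theta bases of one algebra up to a triangular change of basis. The main step, Proposition \ref{compare}, shows that this change of basis is diagonal.

\subsection{Applications}
Let $\mathfrak g$ be a symmetrizable Kac--Moody algebra, and let $\ell>1$ be odd and coprime to its symmetrizing integers. We use the quantum unipotent cells $A_\ep(\mathfrak n_+(w))$ and the quantum function algebras $\mathcal O_\ep(G)$ of \cite[Sect. 6--7]{WY}.

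\begin{thmintro}\label{D}\hfill
\begin{enumerate}
\item[(i)] Every automorphism of $A_\ep(\mathfrak n_+(w))$ that preserves the Frobenius center normalizes the torus of the root lattice grading. If $\mathfrak g$ is finite dimensional and simple of rank $r$, the group of such automorphisms of $A_\ep(\mathfrak n_+)$ is the semidirect product of $(\C^\times)^r$ and the automorphism group of the Dynkin diagram.
\item[(ii)] Let $R$ be $A_\ep(\mathfrak n_+)$ with $r\geq2$, or $\mathcal O_\ep(G)$ with $G$ simple, simply connected and not of type $F_4$ or $E_8$. Then $\Aut(R)$ contains an infinite dimensional vector group whose nontrivial elements do not preserve the Frobenius center.
\end{enumerate}
\end{thmintro}

Thus the Andruskiewitsch--Dumas conjecture, proved for generic $q$ in \cite{Y}, fails at these roots of unity. It becomes true once the Frobenius center is made part of the structure.

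\subsection{Notations}
The standard basis of $\Z^N$ is $e_1,\dots,e_N$, and $[f]_\pm$ has coordinates $\max(\pm f_i,0)$. The coefficient of a monomial or basis vector $y$ in an element $r$ is $[y]r$. The Newton polytope of $r$ in the initial cluster is $\Newt(r)$. Piecewise linear maps are linear on the cones of a finite rational fan. A point of $\R^N$ is \emph{generic} if it lies on no rational hyperplane through the origin. An automorphism \emph{preserves} a subset if it maps the subset onto itself.

\section{Preliminaries on cluster algebras and theta functions}
\subsection{Upper cluster algebras and their quantizations}
The quantum torus $\TT$ of a seed has a basis $\{X^f\mid f\in\Z^N\}$ with $X^fX^g=t^{\La(f,g)}X^{f+g}$. Its cluster variables are $X_i:=X^{e_i}$. Mutation at $k\in\ex$ replaces $X_k$ with
\[
X_k^*:=X^{[b^k]_+-e_k}+X^{[b^k]_--e_k}.
\]
The upper algebra is the intersection of the tori of all seeds in their common skew field of fractions. It contains all cluster variables. We obtain $\U$ for $t=1$, in which case we also write $x_i$ for $X_i$. We obtain $\U_t$ for an indeterminate $t$ \cite{BZ}. We obtain $\U_\ep$ for $t=\ep^{1/2}$, where $\Omega$ suffices in place of $\La$ \cite{NTY}. The algebras $\U(\inv)$ and $\U_\ep(\inv)$ are defined by requiring nonnegative exponents at all $j\in\ninv$ in every seed. The corresponding subalgebra of $\TT$ is denoted by $\TT_\geq$.

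Let $\TT_0$ be the initial torus and $\TT_k$, $k\in\ex$, the adjacent ones. Since $\B$ has full rank, for $t=1$ and for indeterminate $t$ the upper algebra equals
\begin{equation}\label{star}
\textstyle\bigcap_{k\in\{0\}\sqcup\ex}\TT_k,
\end{equation}
see \cite[Corollary 1.9]{BFZ} and \cite[Theorem 5.1]{BZ}. Full rank also implies that a compatible $\La$ exists for some $D$, and its bracket preserves $\U$ \cite{GSV}.

At $t=\ep^{1/2}$, the $\ell$-th powers of the cluster variables are central and satisfy the classical exchange relations. Let $\TT^\ell\subseteq\TT$ be the Laurent polynomial ring in the $X_i^\ell$. The Frobenius center of $\U_\ep(\inv)$ is the intersection of the rings $\TT^\ell\cap\TT_\geq$ over all seeds, and $\Fr:x_i\mapsto X_i^\ell$ identifies it with $\U(\inv)$, see \cite[Theorem 2.5]{WY}. Each $\TT_\geq$ is the localization of $\U_\ep(\inv)$ at the $\ell$-th powers of its mutable variables.

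\subsection{Theta functions}\label{theta}
In this subsection $\B$ has a green-to-red sequence, and either $t=1$, or $t$ is an indeterminate and $D$ is scalar. We write $\U_t$ in both cases.

Set $M^+:=\Z^N\cap\sum_k\R_{\geq0}b^k$, and fix an integral linear function $|\cdot|$ that is positive on $M^+\setminus\{0\}$. We call $|n|$ the \emph{order} of $n$. Let $\widehat\TT$ be the algebra of series supported in finitely many translates of $M^+$. A series is \emph{$g$-pointed} if it is supported in $g+M^+$ and has coefficient $1$ at $X^g$. Set
\[
\CC^\pm:=\{m\in\R^N\mid\pm m_k\geq0,\ \forall k\in\ex\}.
\]
The following results are proved in \cite{GHKK} for $t=1$ and in \cite{DM} in the quantum case. See also \cite{Q} for the basis property.

\smallskip\noindent
{\bf(T1)} The scattering diagram is a collection of walls, which are rational cones of codimension one in $\R^N$. Crossing a wall acts by a continuous automorphism of $\widehat\TT$ that preserves $g$-pointedness. Up to any given order, only finitely many walls act nontrivially. The product along a path depends only on its endpoints. For generic $Q$, let $\iota_Q:\U_t\to\widehat\TT$ be the inclusion followed by the product along a path from the interior of $\CC^+$ to $Q$.

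\smallskip\noindent
{\bf(T2)} For $t=1$, crossing a wall multiplies $X^m$ by $(1+X^p)^{\nu(m)}$. Here $p\in M^+\setminus\{0\}$, and $\nu$ is an integral linear form that vanishes on the wall and on $p$ and is positive on the side being left \cite[Theorem 1.13]{GHKK}. By construction, the logarithms of the products along paths lie in the closed Lie algebra generated by the derivations $x^{jb^k}x_k\partial/\partial x_k$, $j\geq1$, $k\in\ex$.

\smallskip\noindent
{\bf(T3)} The theta functions $\vt_g$, $g\in\Z^N$, form a basis of $\U_t$, and $\vt_g$ is $g$-pointed. The series $\iota_Q(\vt_g)$ is the sum of the final monomials of the broken lines for $g$ that end at $Q$, with the convention $\vt_0=1$. A broken line is a piecewise linear path coming from infinity. Each segment carries a monomial $cX^m$ and has velocity $-m$. The first monomial is $X^g$. Bends occur only at walls, where the monomial is replaced by a term of its image under wall-crossing.

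\smallskip\noindent
{\bf(T4)} The cluster monomials of a seed, with arbitrary frozen exponents, are the $\vt_g$ indexed by the lattice points of a full dimensional cone. The cones of adjacent seeds meet along a facet. The initial cone is $\CC^+$, and a green-to-red sequence ends at a seed with cone $\CC^-$.

\smallskip\noindent
{\bf(T5)} The coefficients of the $\vt_g$ and the structure constants of this basis lie in $\N[t^{\pm1}]$ and specialize at $t=1$ to the classical ones. The coefficients of $\vt_g$ depend on $\La$ only through $D$. Each $\vt_g$ is fixed by the bar anti-involution $t\mapsto t^{-1}$, $X^f\mapsto X^f$.
\smallskip

We write $\vt_g(t)$ when the quantum case has to be distinguished. By (T5), $\Newt(\vt_g(t))=\Newt(\vt_g)$. We also need the following result.

\begin{theorem}[Cheung--Magee--Mandel--Muller \cite{CMMM}]\label{VI}
Let $t=1$. If $r\in\U$ and $[\vt_g]r\neq0$, then $\Newt(\vt_g)\subseteq\Newt(r)$.
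\end{theorem}

Equivalently, for generic $w\in\R^N$ the minima of $w$ on the polytopes $\Newt(\vt_g)$ are pairwise distinct. Hence the theorem holds in the quantum case too.

\begin{lemma}\label{lines}
Let $r\in\U_t$ and $h,m\in\Z^N$.
\begin{enumerate}
\item[(i)] $[X^h]\iota_Q(r)=[\vt_h]r$ for all generic $Q$ sufficiently close to $h$.
\item[(ii)] Let $Q$ be generic. If $b\in\Z^N$ is sufficiently large and its direction is sufficiently close to that of $Q$, then
\[
[\vt_{m+b}](r\vt_b)=t^{\La(m,b)}[X^m]\iota_Q(r).
\]
\item[(iii)] $\Newt(\vt_{a+b})\subseteq\Newt(\vt_a)+\Newt(\vt_b)$ and $\Newt(\vt_{ka})=k\Newt(\vt_a)$ for $k\in\N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) and (ii) we may take $r=\vt_g$ and work up to a fixed order $e$. Let $H$ be a finite union of rational hyperplanes containing the walls that matter.

(i) If $Q$ is close to $h$, the ray $Q+\R_{\geq0}h$ misses $H$. So a broken line with final exponent $h$ is straight, as in \cite[Proposition 6.4]{GHKK}.

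(ii) Let $\sigma$ be the component of $\R^N\setminus H$ containing $Q$. For $b$ as stated, $\sigma$ contains $m+b$ and all $b+n$ with $n\in M^+$, $|n|\leq e$. Choose a generic $Q_1\in\sigma$ close to $m+b$. A broken line for $b$ of order at most $e$, traced backwards from $Q_1$, stays in the convex cone $\sigma$ and is therefore straight. Thus, up to order $e$, we have $\iota_{Q_1}(\vt_b)=X^b$ and $\iota_{Q_1}(r)=\iota_Q(r)$. Now apply (i).

(iii) By pointedness, $\vt_{a+b}$ occurs in $\vt_a\vt_b$. Theorem \ref{VI} gives the first inclusion, and hence $\Newt(\vt_{ka})\subseteq k\Newt(\vt_a)$. For the reverse inclusion take $t=1$. By (T2), multiplying all exponents of a broken line for $a$ by $k>0$ gives a broken line for $ka$, and all coefficients are positive.
\end{proof}

\section{Monomial valuations and the Frobenius center}
In this section no green-to-red sequence is assumed. Until Sect. \ref{proofA} we allow $\ell=1$, so the results apply to $\U$ as well.

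\subsection{Height one primes}
Let $Z^\circ$ and $C^\circ$ be the center and the Frobenius center of $\U_\ep$. For $w\in\R^N$, the formula
\[
v_w\Big(\sum c_fX^f\Big):=\min\{w\cdot f\mid c_f\neq0\}
\]
defines a valuation on $\Fract(\TT_0)$. For a frozen index $j$, set $\ord_j:=v_{e_j}$.

\begin{lemma}\label{primes}\hfill
\begin{enumerate}
\item[(i)] The algebra $\U_\ep$ equals \eqref{star}. The rings $C^\circ$ and $Z^\circ$ are Krull domains. Each of their localizations at a height one prime is a localization of some $\TT_k^\ell$, respectively $Z(\TT_k)$.
\item[(ii)] $C^\circ$ is the ring of $\T[\ell]$-invariants of $Z^\circ$.
\item[(iii)] The valuations $\ord_j$ do not depend on the seed. Hence $\U_\ep(\inv)$ consists of the $r\in\U_\ep$ with $\ord_jr\geq0$ for all $j\in\ninv$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the classical case, $C^\circ=\bigcap_k\TT_k^\ell$. A finite intersection of Krull domains is a Krull domain, and its essential valuations are among theirs. This proves the claims for $C^\circ$.

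The torus $\TT$ of any seed is free over $\TT^\ell$, so it is the intersection of its localizations at the height one primes of $\TT^\ell$. Each of these is the localization of $\U_\ep$ at a height one prime of $C^\circ$, and thus contains some $\TT_k$. Therefore $\U_\ep=\bigcap_k\TT_k$ and $Z^\circ=\bigcap_kZ(\TT_k)$, which gives the remaining claims.

(ii) If $X^f$ is $\T[\ell]$-invariant, then $f\equiv\B n\bmod\ell$ for some $n$. If it is also central, then $Dn\equiv0$, so $f\equiv0$. The invariants of $Z^\circ$ are therefore $\U_\ep\cap\Fract(C^\circ)$. This equals $C^\circ$, because $\TT\cap\Fract(C^\circ)=\TT^\ell$ for every seed.

(iii) At most one of the two monomials of $X_k^*$ involves $X_j$, so $\ord_jX_k^*=0$. Distinct powers of $X_k^*$ have distinct degrees in $X_k$ and cannot cancel. Hence $\ord_j$ is the $X_j$-adic valuation on $\TT_k$ as well.
\end{proof}

\subsection{Invariance of the monomial valuations}
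Set $\VV:=\{v_w\mid w\text{ generic}\}$. A real valuation that is trivial on $\C$ belongs to $\VV$ if and only if its values on $X_1,\dots,X_N$ are linearly independent over $\Q$. For $v\in\VV$, every nonzero element of the skew field has a leading exponent in $\Z^N$. For $r\in\TT_0$, the function $v\mapsto v(r)$ on $\VV$ carries the same information as $\Newt(r)$.

\begin{theorem}\label{val}
Every algebra isomorphism $\U'_\ep\to\U_\ep$ identifies $\VV'$ with $\VV$. In particular, $\VV$ does not depend on the seed.
\end{theorem}
\begin{proof}
We first record a computation. Let $y_1,\dots,y_N\in\C(z_1,\dots,z_N)$ have leading exponents $g_1,\dots,g_N$ for a generic monomial valuation $v$. The operators $z_i\partial/\partial z_i$ do not decrease $v$, so
\begin{equation}\label{jac}
\textstyle\bigwedge_i\dlog y_i=\big(\det(g_1,\dots,g_N)+u\big)\bigwedge_i\dlog z_i,\qquad v(u)>0.
\end{equation}

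Identify the two algebras. The form $\omega:=\bigwedge_i\dlog X_i^\ell$ changes only by a sign under mutation, so it is regular on the spectrum of each $Z(\TT_k)$. The ring $Z(\TT_0')$ is a Laurent polynomial ring in some monomials $z_1,\dots,z_N$, and it is a localization of $Z^\circ$. By Lemma \ref{primes}(i), $\omega$ is regular in codimension one on its spectrum. Thus $\omega=F\bigwedge_i\dlog z_i$ for a nonzero Laurent polynomial $F$.

By \eqref{jac}, $v(F)\geq0$ for all $v\in\VV'$, so $F$ is constant. Applying \eqref{jac} again shows that the leading exponents of the $X_i^\ell$ are linearly independent. Hence the numbers $v(X_i)$ are linearly independent over $\Q$, and $v\in\VV$. The reverse inclusion follows by symmetry.
\end{proof}

\begin{corollary}\label{rigid}\hfill
\begin{enumerate}
\item[(i)] If $y$ is a cluster monomial, $r\in\U_\ep$, and $v(r)\geq v(y)$ for all $v\in\VV$, then $r\in\C y$.
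\item[(ii)] The group $\T$ is the kernel of the action of $\Aut(\U_\ep)$ on $\VV$. The class of an automorphism $\psi$ modulo $\T$ is determined by the polytopes $\Newt(\psi X_i)$.
\item[(iii)] Every automorphism of $\U_\ep$ preserves $C^\circ$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) follows by expanding $r$ in the seed of $y$. By (i), an automorphism that fixes $\VV$ rescales all $X_i$ and $X_k^*$, so it lies in $\T$. The converse is clear. The valuation $v\circ\psi\in\VV$ is determined by the numbers $v(\psi X_i)$, which completes (ii). In particular $\T[\ell]$ is normal, and (iii) follows from Lemma \ref{primes}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}
Let $S$ be $Z(R)$ or $Z_{\Fr}(R)$, and let $S^\circ$ be $Z^\circ$ or $C^\circ$, respectively. By Lemma \ref{primes}, $S$ is a Krull domain whose essential valuations are those of $S^\circ$ and the $\ord_j$, $j\in\ninv$. We claim:

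\smallskip\noindent
($*$) \emph{If no $\ord_j$, $j\in\ninv$, takes the value $1$ on $\Fract(S)$, then every $\psi\in\Aut(R)$ that preserves $S$ extends to an automorphism of $\U_\ep$.}
\smallskip

It suffices to show that $\psi(X_j^\ell)$ is a unit of $S^\circ$ for $j\in\ninv$, since the same then holds for $\psi^{-1}$. Otherwise it lies in a height one prime $\mathfrak p$ of $S$ that comes from $S^\circ$. By Lemma \ref{primes}(i), $R_{\mathfrak p}$ is a localization of a quantum torus. So $R_{\mathfrak p}/\mathfrak pR_{\mathfrak p}$ is a twisted group algebra of a finite group in characteristic $0$, and is semisimple.

The same then holds for $\mathfrak q:=\psi^{-1}(\mathfrak p)$. This prime contains $X_j^\ell$, so it is the prime of $\ord_j$. The image of $X_j$ in $R_{\mathfrak q}/\mathfrak qR_{\mathfrak q}$ is normal and nilpotent, hence zero. But $\ord_j\geq2$ on $\mathfrak qR_{\mathfrak q}$, while $\ord_jX_j=1$. This proves ($*$).

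The hypothesis of ($*$) always holds for the Frobenius center, so part (i) follows from Corollary \ref{rigid}(ii). For the full center it is condition (a). So (a) implies (b), by Corollary \ref{rigid}(iii), and (b) implies (c), by part (i).

Assume (c), and let $\delta$ be a locally nilpotent derivation. Since $\C$ is uncountable, $\exp(s\delta)\in\T$ for some $s\neq0$. This operator is both locally unipotent and diagonalizable, so $\delta=0$. Thus (c) implies (d).

Finally, suppose that $z=X^f$ is central and $f_j=1$ for some $j\in\ninv$. Set $y:=\prod_{i\neq j}X_i^\ell$. Then $R[y^{-1}]$ is a polynomial ring in $z$ over the quantum torus generated by the $X_i^{\pm1}$, $i\neq j$. The derivation $\partial:=\partial/\partial z$ is locally nilpotent, kills $y$, and extends to the localizations $(\TT_k)_\geq[y^{-1}]$. The algebras $(\TT_k)_\geq$ are finitely generated, so for large $a$ they are all stable under $y^a\partial$. So is their intersection $R$, and (d) fails. \qed

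\medskip
In the last case we obtain automorphisms
\begin{equation}\label{wild}
\exp(c\,\partial)\in\Aut(R),\qquad c\in y^a\C[y].
\end{equation}
They send $X_j^\ell$ to $X_j^\ell(1+cz^{-1})^\ell$. For $c\neq0$ this has a term of degree $\ell-1$ in $X_j$, so it is not in the Frobenius center.

\section{Invariance of the theta basis}
\subsection{Comparison of two theta bases}
We return to the setting of Sect. \ref{theta}. Suppose that one algebra $\U_t$ is the upper cluster algebra, or the upper quantum cluster algebra, of two seeds $\Sigma$ and $\Sigma'$ as in that subsection. They are not assumed to be mutation equivalent. Objects attached to $\Sigma'$ are primed, and pointedness refers to $\Sigma$.

\begin{lemma}\label{poisson}
Let $t=1$. The Poisson bracket of $\Sigma$ satisfies $\{x_i',x_j'\}=\La'_{ij}x_i'x_j'$ for a constant matrix $\La'$, and $\La'(b'^k,e_i)=0$ for $i\neq k$. The maps $\iota_Q$ and $\iota'_Q$ are Poisson.
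\end{lemma}
\begin{proof}
We have $v(\{r,r'\})\geq v(r)+v(r')$ for all $v\in\VV=\VV'$. By Corollary \ref{rigid}(i), the bracket of two variables in any cluster obtained from $\Sigma'$ is a multiple of their product. For $\Sigma'$ itself this is the first claim, and for its mutation at $k$ it gives the second. The second claim implies that the derivations in (T2) are Poisson, for either seed. The third claim follows.
\end{proof}

In the classical case, $\La'$ will denote the matrix in this lemma.

\begin{proposition}\label{compare}
Let $\Psi$ be a bijection of $\Z^N$ such that $\Psi^{\pm1}$ are piecewise linear. Assume that there are nonzero scalars $s(g)$ such that $\eta_g:=s(g)\vt'_{\Psi g}$ is $g$-pointed for all $g$, and $\eta_g=\vt_g$ for $g\in\CC^\pm$. Then $\eta_g=\vt_g$ for all $g$.
\end{proposition}
\begin{proof}
We use repeatedly that an $a$-pointed element of $\U_t$ is $\vt_a$ plus a combination of the $\vt_{a+n}$, $n\in M^+\setminus\{0\}$, and likewise for the basis $\{\eta_g\}$.

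\smallskip
\emph{Step 1: transporting the expansions of $\Sigma'$.} Consider a full dimensional cone on which $\Psi$ equals a linear map $L$. Then $L\in GL_N(\Z)$. For lattice points $a,b$ of this cone, compute $[\eta_{a+b}](\eta_a\eta_b)$ from the leading terms in each seed:
\[
t^{\La(a,b)}=t^{\La'(La,Lb)}\,s(a)s(b)/s(a+b).
\]
It follows that $\La(a,b)=\La'(La,Lb)$. In the quantum case one sees this by interchanging $a$ and $b$, and for $t=1$ by making the same computation for $\{\eta_a,\eta_b\}$. Moreover, $s$ agrees on the cone with a character $\chi$ of $\Z^N$.

For a generic $Q$ in the cone, define $\kappa_Q(r)$ by making the substitution $X'^{Lm}\mapsto\chi(m)^{-1}X^m$ in $\iota'_{LQ}(r)$. The map $\kappa_Q$ respects products, and also brackets if $t=1$. Lemma \ref{lines}(i)--(ii) for $\Sigma'$ becomes
\begin{align}
[X^h]\kappa_Q(r)&=[\eta_h]r&&\text{for $Q$ close to $h$},\label{k1}\\
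t^{\La(m,b)}[X^m]\kappa_Q(r)&=[\eta_{m+b}](r\eta_b)&&\text{for large $b$ with direction near $Q$}.\label{k2}
\end{align}
By \eqref{k2}, $\kappa_Q$ sends $a$-pointed elements to $a$-pointed series. So it is a homomorphism $\U_t\to\widehat\TT$, just like $\iota_Q$.

\smallskip
\emph{Step 2: the first discrepancy.} Call $n\in M^+\setminus\{0\}$ a \emph{discrepancy} if one of the following holds:
\begin{itemize}
\item $[\vt_{g+n}]\eta_g\neq0$ for some $g$;
\item $[X^{a+n}](\iota_Q-\kappa_Q)(r)\neq0$ for some generic $Q$, some $a$ and some $a$-pointed $r$.
\end{itemize}
Suppose that discrepancies exist, and choose one, $n$, of least order. Set
\[
c(g):=[\vt_{g+n}]\eta_g,\qquad\delta_Q(a):=[X^{a+n}](\iota_Q-\kappa_Q)(r),\qquad\lambda:=\La(n,\cdot),
\]
where $r$ is $a$-pointed. By minimality, $\delta_Q(a)$ does not depend on $r$. Write $n=\sum n_kb^k$. Then $\lambda(m)=\sum n_kD_{kk}m_k$, so $\lambda$ is positive on the interior of $\CC^+$ and negative on the interior of $\CC^-$.

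Applying $\iota_Q-\kappa_Q$ to $\vt_a\vt_b$ gives
\[
\delta_Q(a+b)=t^{\lambda(b)}\delta_Q(a)+t^{-\lambda(a)}\delta_Q(b).
\]
For $t=1$, applying it to $\{\vt_a,\vt_b\}$ gives in addition
\[
\La(a,b)\,\delta_Q(a+b)=\La(a+n,b)\,\delta_Q(a)+\La(a,b+n)\,\delta_Q(b).
\]
Set $\langle k\rangle:=t^k-t^{-k}$ in the quantum case and $\langle k\rangle:=k$ for $t=1$. Interchanging $a$ and $b$ in the first identity in the quantum case, or combining the two identities for $t=1$, we obtain $\delta_Q(a)\langle\lambda(b)\rangle=\delta_Q(b)\langle\lambda(a)\rangle$. Therefore
\begin{equation}\label{mu}
\delta_Q(a)=\mu(Q)\langle\lambda(a)\rangle
\end{equation}
for a scalar $\mu(Q)$. This scalar can be read off from one coefficient of $(\iota_Q-\kappa_Q)(r)$ for one fixed $r$. By (T1) for both seeds and the piecewise linearity of $\Psi$, the function $\mu$ is constant on the generic points of each chamber of a finite arrangement of rational hyperplanes. We include $\Ker\lambda$ in the arrangement.

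\smallskip
\emph{Step 3: propagation.} Let $h\in\Z^N$. Apply Lemma \ref{lines}(i) and \eqref{k1} to $r=\eta_{h-n}$. Since $\lambda(n)=0$, this gives
\begin{equation}\label{key}
c(h-n)=\delta_Q(h-n)=\mu(Q)\langle\lambda(h)\rangle\quad\text{for all generic $Q$ close to $h$}.
\end{equation}
The left-hand side does not depend on $Q$. If two chambers share a facet that is not contained in $\Ker\lambda$, then this facet contains a lattice point $h$ with $\lambda(h)\neq0$. By \eqref{key}, $\mu$ has the same value on both chambers. Hence $\mu$ is constant on each of the half-spaces $\{\lambda>0\}$ and $\{\lambda<0\}$.

For lattice points $a,b\in\CC^+$ we have $\vt_a\vt_b=t^{\La(a,b)}\vt_{a+b}$, and the two bases agree on $\CC^+$. By Lemma \ref{lines}(ii) and \eqref{k2}, $\iota_Q(\vt_a)=X^a=\kappa_Q(\vt_a)$ for generic $Q\in\CC^+$. So $\mu=0$ on $\CC^+$, and in the same way on $\CC^-$. These cones lie on opposite sides of $\Ker\lambda$, and thus $\mu=0$ everywhere. By \eqref{mu} and \eqref{key}, $c$ and all $\delta_Q$ vanish. This contradicts the choice of $n$.
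\end{proof}

\subsection{Matching the index sets}
From now until the end of the section, $t=1$.

\begin{lemma}\label{match}
There is a bijection $\Psi$ of $\Z^N$ such that $v(\vt'_{\Psi g})=v(\vt_g)$ for all $g$ and all $v\in\VV$. The maps $\Psi^{\pm1}$ are piecewise linear.
\end{lemma}
\begin{proof}
The two transition matrices between the bases are mutually inverse. So for each $g$ there is a $g'$ such that $\vt'_{g'}$ occurs in $\vt_g$ and $\vt_g$ occurs in $\vt'_{g'}$. By Theorems \ref{VI} and \ref{val}, these two elements have the same values on $\VV=\VV'$. The index of a theta function is determined by its Newton polytope. Hence $g'$ is unique, and by symmetry $\Psi:g\mapsto g'$ is a bijection.

Let $w\in\Z^N$ satisfy $w\cdot b'^k\geq0$ for all $k$. Such vectors span $\Q^N$, so it is enough to show that
\[
F(g):=w\cdot\Psi g=v'_w(\vt'_{\Psi g})=v'_w(\vt_g)
\]
is piecewise linear. The valuation $v'_w$ is a limit of elements of $\VV$. By Lemma \ref{lines}(iii), $F$ is superadditive and homogeneous. It therefore extends to a concave, positively homogeneous, Lipschitz function on $\R^N$.

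Suppose that $F$ is differentiable at $Q\neq0$. By concavity, the integers $F(b+a)-F(b)$ converge to $dF_Q(a)$ when the lattice point $b$ tends to infinity with direction tending to that of $Q$. So $dF_Q$ is integral. These differentials are bounded, so there are finitely many of them, and $F$ is their minimum. The same argument applies to $\Psi^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Identify $\U'$ with $\U$ by the given isomorphism. By Lemma \ref{match}, $\vt'_{\Psi g}$ has the same Newton polytope as $\vt_g$, so a multiple of it is $g$-pointed. For $g\in\CC^\pm$ this multiple is $\vt_g$, by Corollary \ref{rigid}(i). Proposition \ref{compare} gives
\[
\vt_g=s(g)\vt'_{\Psi g},\qquad\forall g\in\Z^N.
\]
It remains to determine the scalars.

Let $y_i=s_ix_i'$ and $y_k^*$ be the multiples of $x_i'$ and $x_k'^*$ that belong to $\{\vt_g\}$. Let $\sigma$ and $\sigma_k$ be the preimages under $\Psi$ of the cones of $\Sigma'$ and of its mutation at $k$. For lattice points $a,b\in\sigma$, the product $\vt_a\vt_b$ is a multiple of one theta function, so it equals $\vt_{a+b}$. Thus $\sigma$ is a convex cone on which $\Psi$ is linear, and all cluster monomials in the $y_i$ are theta functions. By Lemma \ref{lines}(ii), $\iota_Q(\vt_a)=X^a$ for $a\in\sigma$ and generic $Q\in\sigma$. The same statements hold for $\sigma_k$.

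Cross from $\sigma_k$ to $\sigma$ at a general point of their common facet. By (T2), for $Q\in\sigma$ the series $\iota_Q(y_ky_k^*)$ is a monomial with coefficient $1$ times a product of binomials $1+X^p$, $p\in M^+\setminus\{0\}$. By the exchange relation, it has exactly two terms. So there is exactly one binomial, and
\[
y_ky_k^*=y^{[b'^k]_+}+y^{[b'^k]_-}.
\]
Comparing this with the exchange relation for $x'_k$ shows that $(s_1,\dots,s_N)\in\T'$. After composing the isomorphism with this element, we may assume that $x_i'=y_i$.

Fix $g$, and choose $m\in\N^N$ such that $y^m\vt_g$ is a polynomial in the $y_i$. The monomials in the $y_i$ are theta functions. So by (T5) the coefficients of this polynomial lie in $\N$, and $s(g)$ is one of them. On the other hand, $y^m\vt'_{\Psi g}$ is an integer polynomial in the $y_i$, hence an integer Laurent polynomial in the $x_i$. Its leading coefficient is $s(g)^{-1}$. Therefore $s(g)=1$.

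The factorization is unique because a nontrivial element of $\T'$ does not permute the theta basis. Normality of $\T$ is Corollary \ref{rigid}(ii). \qed

\section{Quantization of automorphisms}
In this section we assume the hypotheses of Theorem \ref{C} and write $D=dI$. For $\ga\in\Gamma$, define $\ga g$ by $\ga(\vt_g)=\vt_{\ga g}$. On $\CC^+$ this map is given by a matrix $A\in GL_N(\Z)$. By Lemma \ref{poisson} the matrix $\La^\ga$ exists, and leading terms show that $\La^\ga=A^\top\La A$. It does not change when $\ga$ is multiplied by an element of $\T$.

\subsection{Lifting to generic $q$}
\begin{theorem}\label{lift}
Let $\ga\in\Gamma_\ell$. Then $\B^\top\La^\ga=[D\;0]$, and $\vt_g(t)\mapsto\vt_{\ga g}(t)$ defines an isomorphism $\widehat\ga$ from the upper quantum cluster algebra $\U_t^\ga$ of $(\La^\ga,\B)$ onto $\U_t$.
\end{theorem}
\begin{proof}
Since $\ga$ normalizes $\T$, the matrix $A$ preserves the lattice $\B\Z^{\ex}$. Thus $Ab^k$ is primitive in this lattice, and $\La^\ga(b^k,\cdot)=\La(Ab^k,A\,\cdot)$ is $d$ times a primitive linear form. By Lemma \ref{poisson}, that form is $\pm$ the $k$-th coordinate. The sign is $+$ because $-d\not\equiv d\bmod\ell$.

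By (T5), a product of quantum theta functions involves exactly the same basis elements as the classical product. A coefficient that is classically $1$ is a power of $t$. In particular,
\[
\vt_{Aa}(t)\vt_{Ab}(t)=t^{\La^\ga(a,b)}\vt_{A(a+b)}(t),\qquad a,b\in\CC^+\cap\Z^N.
\]
So $X^a\mapsto\vt_{Aa}(t)$ extends to an embedding $\widehat\ga$ of skew fields, which commutes with the bar involutions.

Let $x_k^*=\vt_h$. The classical exchange relation shows that
\[
\vt_{\ga h}(t)=\widehat\ga\big(t^iX^{[b^k]_+-e_k}+t^jX^{[b^k]_--e_k}\big)
\]
for some integers $i,j$. Bar invariance forces $i=j=0$, so $\widehat\ga(X_k^*)=\vt_{\ga h}(t)$.

Consider the image under $\ga$ of the initial cluster or of an adjacent one. Each $\vt_g$ becomes a combination of monomials in this cluster after multiplication by one such monomial. By (T5), the same is true of $\vt_g(t)$. Hence $\U_t\subseteq\widehat\ga(\U_t^\ga)$, by \eqref{star}.

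The elements $\eta_g:=\widehat\ga(\vt_{\ga^{-1}g}(t))$ form a basis of $\widehat\ga(\U_t^\ga)$. Regard each $v\in\VV$ also as a monomial valuation over $\C(t)$. Quantum and classical theta functions have the same Newton polytopes. So $v\circ\widehat\ga$ is the monomial valuation with the same weights as $v\circ\ga$, and $v(\eta_g)=v(\vt_g)$. These numbers are pairwise distinct. It follows that $\vt_g(t)$ is a combination of the $\eta_h$ with $\Newt(\vt_h)\subseteq\Newt(\vt_g)$.

A given polytope contains $\Newt(\vt_h)$ for only finitely many $h$. By counting dimensions, the corresponding $\eta_h$ and $\vt_h(t)$ span the same space. Therefore $\widehat\ga(\U_t^\ga)=\U_t$ and $\Newt(\eta_g)=\Newt(\vt_g)$.

The coefficient $[X^g]\eta_g$ is one of the coefficients of $\vt_{\ga^{-1}g}(t)$. It is bar invariant, lies in $\N[t^{\pm1}]$, and specializes to $[x^g]\vt_g=1$. So it equals $1$, and $\eta_g$ is $g$-pointed. If $g\in\CC^\pm$, then $\Newt(\vt_h)\subseteq\Newt(\vt_g)$ only for $h=g$, by Corollary \ref{rigid}(i), and so $\eta_g=\vt_g(t)$. Proposition \ref{compare}, with $\Psi=\ga^{-1}$, completes the proof.
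\end{proof}

\subsection{The theta basis at a root of unity}
Specialization at $t=\ep^{1/2}$ commutes with mutation \cite[Sect. 5]{NTY}, so it sends $\vt_g(t)$ to a $g$-pointed element $\vt_g^\ep\in\U_\ep$.

\begin{proposition}\label{basis}
The $\vt_g^\ep$ form a basis of $\U_\ep$. If $\vt_g^\ep$ occurs in $r\in\U_\ep$, then $\Newt(\vt_g)\subseteq\Newt(r)$. In particular, $\Newt(\vt_g^\ep)=\Newt(\vt_g)$.
\end{proposition}
\begin{proof}
Linear independence follows from pointedness. For nonzero $r\in\U_\ep$, consider the determinant of left multiplication by $r$ on the skew field, viewed as a vector space over $\Fract(C^\circ)$. It lies in $\TT^\ell$ for every seed, so it equals $\Fr(\rho)$ for some $\rho\in\U$.

Compute it in the basis $X^f$, $f\in\{0,\dots,\ell-1\}^N$. For $v\in\VV$, the unique term of least value comes from the leading monomial of $r$, so $v(\Fr\rho)=\ell^Nv(r)$. Hence $\Newt(\rho)=\ell^{N-1}\Newt(r)$.

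Fix a generic $w$ that is positive on $M^+\setminus\{0\}$, and let $g$ be the leading exponent of $r$ for $v_w$. Then $\vt_{\ell^{N-1}g}$ occurs in $\rho$. Theorem \ref{VI} and Lemma \ref{lines}(iii) give $\Newt(\vt_g)\subseteq\Newt(r)$. Subtracting a multiple of $\vt_g^\ep$ from $r$ increases $v_w$ without leaving $\Newt(r)$. This process ends after finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
(i) Let $\ga\in\Gamma_\ell$. At $t=\ep^{1/2}$, the quantum tori and the theta functions for $\La^\ga$ and $\La$ coincide, by (T5). Theorem \ref{lift} is an identity between structure constants in $\Z[t^{\pm1}]$. Specializing it shows that $\widehat\ga:\vt_g^\ep\mapsto\vt^\ep_{\ga g}$ is an automorphism of $\U_\ep$.

Conversely, let $\psi\in\Aut(\U_\ep)$. By Corollary \ref{rigid}(iii) and Theorem \ref{B}, $\Fr^{-1}\psi\Fr=\ga\tau$ with $\ga\in\Gamma$ and $\tau\in\T$. Since $\psi(X_i)^\ell=\Fr(\ga\tau x_i)$, we have $\Newt(\psi X_i)=\Newt(\vt_{Ae_i})$. The leading monomials $X^{Ae_i}$ of the $\psi(X_i)$ satisfy the same commutation relations as the $X_i$. So $A^\top\La A\equiv\La\bmod\ell$, that is, $\ga\in\Gamma_\ell$. By Proposition \ref{basis} and Corollary \ref{rigid}(ii), $\psi\in\widehat\ga\,\T$. This proves that $\Aut(\U_\ep)=\T\rtimes\Gamma_\ell$.

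Comparing Newton polytopes and leading coefficients shows that $\widehat\ga$ restricts to $\ga$ on the Frobenius center. An element $\tau\in\T$ restricts to $\tau^\ell$. The torsion of $\Z^N/\B\Z^{\ex}$ is killed by $d$, which is coprime to $\ell$, so $\tau\mapsto\tau^\ell$ is surjective. This gives the exact sequence.

(ii) By ($*$) and Corollary \ref{rigid}(iii), $\Aut(R,Z_{\Fr}(R))$ is the stabilizer of $R$ in $\Aut(\U_\ep)$. By Lemma \ref{primes}(iii), Theorem \ref{VI} and Proposition \ref{basis}, both $R$ and $\U(\inv)$ are spanned by the theta functions indexed by those $g$ for which $\ord_j\vt_g\geq0$ for all $j\in\ninv$. Now apply (i).

(iii) The Poisson statement follows from Theorem \ref{B}. By Theorem \ref{lift}, $\Gamma_0$ acts on $\U_t$. Let $\psi\in\Aut_{\C(t)}(\U_t)$. Choose $\ep^{1/2}$ of order $\ell>1$ satisfying (Coprime) that is neither a zero nor a pole of any nonzero coefficient of the elements $\psi^{\pm1}(X_i)$.

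Let $u$ be the valuation on the skew field that assigns to a Laurent polynomial the least order of vanishing of its coefficients at $t=\ep^{1/2}$. Its residue skew field is $\Fract(\U_\ep)$. The residues of the $\psi(X_i)$ are nonzero. They generate this skew field, as one sees by reducing the identities $X_j=\psi(\psi^{-1}X_j)$. A proper prime quotient of a root of unity quantum torus has a center of smaller transcendence degree. So the monomials in these residues are linearly independent, and $u\circ\psi=u$.

By Proposition \ref{basis}, $\psi$ therefore reduces to an automorphism of $\U_\ep$. By (i) and the choice of $\ep$, there is a $\ga\in\Gamma$ with $\Newt(\psi X_i)=\Newt(\vt_{\ga e_i})$ for all $i$. By Corollary \ref{rigid}(i), this polytope contains the Newton polytope of no other theta function. So $\psi(X_i)$ is a multiple of $\vt_{\ga e_i}(t)$, by Theorem \ref{VI}. The commutation relations give $\La^\ga=\La$.

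Finally, $\widehat\ga^{-1}\psi$ rescales the $X_i$ by some $\tau\in(\C(t)^\times)^N$. The image of $X_k^*$ lies in $\TT_k$ only if $\tau^{b^k}=1$. Hence $\tau\in\T(\C(t))$. \qed

\section{Automorphisms of quantum groups and quantum unipotent cells}
\begin{lemma}\label{equal}
Let $R$ be one of the algebras in Theorem \ref{D}. Then $R=\U_\ep(\varnothing)$ for its standard seed, and the two Frobenius centers agree.
\end{lemma}
\begin{proof}
By \cite[Theorems 6.1 and 7.2]{WY}, $R$ is generated by the root of unity cluster variables, and its Frobenius center $C$ is generated by their $\ell$-th powers. The classical cluster algebra equals its upper cluster algebra, see \cite[Sect. 6.2]{WY} and \cite{GY}. So $C$ is the Frobenius center of $\U_\ep(\varnothing)$.

By Lemma \ref{primes}, the localizations of $R$ and $\U_\ep(\varnothing)$ at a height one prime of $C$ are the same localization of some $(\TT_k)_\geq$. The $C$-module $R$ is finitely generated and projective, by the PBW basis in the unipotent case and by \cite{DL} for $\mathcal O_\ep(G)$. So $R$ is the intersection of these localizations, and it contains $\U_\ep(\varnothing)$.
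\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
(i) The grading torus acts faithfully and rescales the cluster variables, and its rank is the number of frozen variables \cite[Sect. 7.3]{WY}. So it is the identity component of $\T$, and the first claim follows from Theorem \ref{A}(i).

An automorphism of $A_\ep(\mathfrak n_+)$ that normalizes this torus permutes the weight spaces through an automorphism of the root lattice. The latter preserves the character $\prod_{\beta>0}(1-e^\beta)^{-1}$. It therefore permutes the positive roots and is a diagram automorphism. The weight spaces of the simple roots are one dimensional and generate the algebra, so the automorphism is a diagram automorphism composed with a rescaling. All such automorphisms preserve the Frobenius center.

(ii) Let $\varpi_i$ be a fundamental weight. In $A_\ep(\mathfrak n_+)$, the frozen monomial attached to a dominant weight $\mu$ is central if $(1+w_0)\mu=0$ \cite[Sect. 7.2]{WY}. Take $\mu=\varpi_i$ if $-w_0\varpi_i=\varpi_i$, and $\mu=\varpi_i-w_0\varpi_i$ otherwise. In $\mathcal O_\ep(G)$, the frozen monomial $\Delta_{w_0\varpi_i,\varpi_i}\Delta_{-w_0\varpi_i,-\varpi_i}^{\ell-1}$ is central \cite[Sect. 6.3]{WY}. In both cases condition (a) of Theorem \ref{A} fails and $N>1$. The automorphisms \eqref{wild} form the required group.
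\end{proof}

\end{document}
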